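\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title{Spectral measures and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An expansive integer matrix $R$ and a finite set $B\subset\bz^d$ determine a self-affine probability measure $\mu_B$. We prove that, in every sufficiently large fixed dimension, no algorithm decides whether $L^2(\mu_B)$ has an orthonormal basis of exponentials. Hence no condition that can be tested by a finite computation, as the Hadamard condition can, characterizes the spectral self-affine measures. The proof encodes Diophantine equations in the Fourier zeros of $\mu_B$. It uses a planar tile without a spectrum, a gap principle for lacunary sums, and Ramsey's theorem.
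\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An affine iterated function system is given by finitely many integers: the entries of a matrix $R$ and of a set $B$ of digits. One would like to read off from these integers whether the invariant measure $\mu_B$ has a Fourier basis. The question goes back to Jorgensen and Pedersen \cite{JP98}, who showed that the quarter Cantor measure has such a basis and the middle-third Cantor measure does not.

The main sufficient condition is that $(R,B)$ be part of a Hadamard triple. Sufficiency was proved on the line by \L aba and Wang \cite{LaWa02}. In search of an algorithmic construction of the bases, Dutkay and Jorgensen \cite{DJ10} decomposed the associated representation of the Cuntz algebra, and showed that in higher dimensions it can have parts which do not come from cycles. Dutkay, Haussermann and Lai \cite{DHL19} then proved sufficiency in all dimensions.

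The condition is not necessary. Wider finite conditions were found in \cite{AL22}, and a classification on the line was proposed in \cite{AHL22}. Necessary conditions on the weights and on the contraction ratio are proved in \cite{DC21,Lu26}, and complete answers for special digit sets in \cite{Dai12,AHL22}, among many other papers. We show that the general classification problem has no effective solution.

\begin{theorem}\label{thmain}
There is an integer $d_0$ with the following property. For each fixed $d\geq d_0$, no algorithm decides, given an expansive integer $d\times d$ matrix $R$ and a finite set $B\subset\bz^d$ with $0\in B$, whether $\mu_B$ is spectral. In fact, the set of pairs $(R,B)$ for which $\mu_B$ is not spectral is not recursively enumerable.
\end{theorem}

In particular, for every sound recursively axiomatized theory there is a non-spectral $\mu_B$ whose non-spectrality the theory cannot prove. Our $d_0$ is very large and our matrices are not diagonalizable. The theorem makes no assertion about small dimensions or about scalar matrices.

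The closest results that we know are the undecidability of translational monotilings, due to Greenfeld and Tao \cite{GT23}, and that of some topological properties of graph-directed self-affine sets, due to Jolivet and Kari \cite{JK14}. The latter uses several different linear parts. Here there is a single matrix, and the reduction is from Hilbert's tenth problem.

Our measures are convolutions of two parts. The first, studied in section 2, is Lebesgue measure on a planar self-affine tile which has far too few orthogonal exponentials. The missing orthogonality has to come from the second part, defined in section 3. This is an infinite convolution of finite planar sets, placed in directions that change with the scale. Each factor supplies only a limited amount of orthogonality, so many factors must be involved for one and the same pair of frequencies. This gives an overdetermined linear system, which is solvable when the scales encode a zero of a given polynomial. In section 4 we construct a spectrum from a zero, and in section 5 we extract a zero from an arbitrary spectrum.

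Several ingredients are borrowed. Tiles without spectra were discovered by Kolountzakis and Matolcsi \cite{KM06}. We need the recent rank-two example of Zhang \cite{Zha26}, because in the plane we can arrange for the Fourier zeros to be isolated. Thickening a finite example by a large cube is a device of Tao \cite{Tao04}. Our planar tile has digits of product form \cite{LW96,AL22}. We recall from work of Somlai the observation that the product of a tile and its complement is spectral. Polynomials were encoded by powers of unipotent matrices in \cite{BHHKP08}, and Lemma \ref{lemgap} is a variant of the gap principle for lacunary polynomials \cite{Len99}.

\begin{definition}
Let $e_t(x)=e^{2\pi it\cdot x}$, and let $\widehat\mu(t)=\int e_t\,d\mu$. A probability measure $\mu$ is {\it spectral}, with {\it spectrum} $\Lambda$, if $\{e_\lambda:\lambda\in\Lambda\}$ is an orthonormal basis for $L^2(\mu)$. For a finite set $B$, let $\delta_B$ be the uniform probability measure on $B$, and let $\chi_B=\widehat{\delta_B}$.

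Let $R$ be an expansive integer matrix, that is, one whose eigenvalues have modulus greater than $1$, and let $B\subset\bz^d$ be finite. The invariant measure $\mu_B=\mu_{R,B}$ of the maps $\tau_b(x)=R^{-1}(x+b)$ is the law of $\sum_{k\geq1}R^{-k}b_k$, where the $b_k$ are independent and uniform on $B$. We call $(R,B,L)$ a {\it Hadamard triple} if $L\subset\bz^d$ is a spectrum for $\delta_{R^{-1}B}$.
\end{definition}

We will quote the following results. A subset $F$ of a finite abelian group is {\it spectral} if $\#F$ characters of the group are pairwise orthogonal on $F$.

\begin{theorem}\label{thknown}
The following assertions hold.
\begin{enumerate}
\item[(i)] \cite{DHL19} If $(R,B,L)$ is a Hadamard triple, then $\mu_B$ is spectral. If moreover $\widehat\mu_B$ does not vanish identically on any coset of $\bz^d$, then $\mu_B$ has a spectrum contained in $\bz^d$.
\item[(ii)] \cite{Zha26} Some finite abelian group with two generators has a translational tile which is not spectral.
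\item[(iii)] \cite{Mat93} There are $\nu,q$ such that the set of integer polynomials in $\nu$ variables, of degree at most $q$ and with no zero in $\bz^\nu$, is not recursively enumerable.
\item[(iv)] \cite{FG93} For every $n$ there is $t$ such that each $t\times t$ array of distinct real numbers has a lexicographically ordered $n\times n$ subarray. In particular, either the rows or the columns of this subarray have pairwise disjoint convex hulls.
\end{enumerate}
\end{theorem}

\section{Measures associated to non-spectral tiles}

In this section we construct planar measures $\rho_h$ whose failure to be spectral grows exponentially with $h$. We measure this failure by the amount of orthogonality that an auxiliary Hilbert space has to provide.

\begin{lemma}\label{lemtile}
There are an integer $m$ and finite sets $F_0,E\subset\bz^2$, both containing $0$, such that:
\begin{enumerate}
\item[(i)] the sums $f+e$, with $f\in F_0$ and $e\in E$, represent each class of $\bz^2/m\bz^2$ exactly once;
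\item[(ii)] at most $\#F_0-1$ exponentials with frequencies in $m^{-1}\bz^2$ are pairwise orthogonal on $F_0$;
\item[(iii)] $\chi_{F_0}$ and $\chi_E$ have finitely many zeros modulo $\bz^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $G=\overline F\oplus\overline E$ from Theorem \ref{thknown}(ii), with $\overline F$ not spectral, and write $G$ as a quotient of $\bz^2/m\bz^2$ by a subgroup of order $a$. Let $F_0$ be the preimage of $\overline F$, and let $E$ consist of one preimage of each point of $\overline E$. This gives (i). The characters of $\bz^2/m\bz^2$ form $a$ cosets of $\widehat G$. At most $\#\overline F-1$ characters from each coset are pairwise orthogonal on $F_0$, which gives (ii).

Both sets have at least three points. Indeed, a tile with at most two points is spectral, as is $G$ itself. If $\overline E=\{0,g\}$, then the characters whose value at $g$ has argument in $[0,\pi)$ form a spectrum for $\overline F$.

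Choose representatives in $\bz^2$ for each set, moving three of them so far out that the convex hull is a non-degenerate triangle, and translate so that the set contains $0$. Let $p(z)$ be the Laurent polynomial $\sum z^b$ of one of the sets. The Newton polygon of a common factor of $p(z)$ and $p(z^{-1})$ is a Minkowski summand of a triangle and of its negative, so it is a point. Hence the two polynomials are coprime and have finitely many common zeros. On the torus they are complex conjugates, and (iii) follows.
\end{proof}

\begin{definition}\label{defrho}
Fix an integer $\kappa$ so large that every zero $\zeta$ of $\chi_{F_0}$ with $m\zeta\in\bz^2+(-1/\kappa,1/\kappa)^2$ satisfies $m\zeta\in\bz^2$. Put
$$M=m\kappa,\qquad F=F_0+m\{0,\dots,\kappa-1\}^2.$$
For $S\subset\bz^2$ write $S^{(n)}=S+MS+\dots+M^{n-1}S$.

The set $F+E$ is a complete residue system modulo $M$. So $\rho_0:=\mu_{MI,F+E}$ is normalized Lebesgue measure on a compact set $T$ of area at least $1$, and $M^hT$ is the essentially disjoint union of the translates of $T$ by $(F+E)^{(h)}$; see \cite{LW96}. Define
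$$\rho_h=\delta_{F^{(h)}}*\rho_0.$$
\end{definition}

\begin{proposition}\label{prclique}
There are constants $\delta>0$ and $h_0$ with the following property. Let $h\geq h_0$, let $\K$ be a non-zero Hilbert space, and let $\{e_{u_\lambda}\otimes\psi_\lambda\}_{\lambda\in\Lambda}$ be an orthonormal basis for $L^2(\rho_h)\otimes\K$. Then there is $Y\subset\Lambda$ with $\#Y\geq2^{\delta h}$ such that, for distinct $\lambda,\lambda'\in Y$,
$$\psi_\lambda\perp\psi_{\lambda'}\quad\mbox{and}\quad u_\lambda-u_{\lambda'}\in U_h:=\left(M^{-h}\bz^2\cap(-1,1)^2\right)\setminus\{0\}.$$
\end{proposition}

\begin{proof}
Call distinct $\lambda,\lambda'$ {\it linked} if $\widehat\rho_h(u_\lambda-u_{\lambda'})\neq0$. In that case $\psi_\lambda\perp\psi_{\lambda'}$. Define the weight of $S\subset\Lambda$ by
$$w(S)=\sup_{\|\psi\|=1}\sum_{\lambda\in S}|\ip{\psi}{\psi_\lambda}|^2.$$
The weight is subadditive. If $S$ is partitioned so that elements of different parts are always linked, then $w(S)$ is the supremum of the weights of the parts. In particular, $w(S)\leq1$ if $u_\lambda$ is constant on $S$.

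Choose $0<\epsilon\leq1$ such that $\widehat\rho_0$ has no zero in $(-\epsilon,\epsilon)^2$. For a unit vector $\psi$, Parseval's identity gives
$$\sum_\lambda|\widehat\rho_h(\xi-u_\lambda)|^2|\ip{\psi}{\psi_\lambda}|^2=1,\quad(\xi\in\br^2).$$
The density of $\rho_h$ is at most $(\#F)^{-h}$, so $\int|\widehat\rho_h|^2\leq(\#F)^{-h}$. Integrating over $\xi\in[0,\epsilon)^2$, we get
$$\epsilon^2\leq(\#F)^{-h}\sup_{v\in\br^2}w\left(\{\lambda:u_\lambda\in v+[0,\epsilon)^2\}\right).$$
After a common translation of the $u_\lambda$, the set $S=\{\lambda:u_\lambda\in[0,\epsilon)^2\}$ therefore has weight at least $\frac12\epsilon^2(\#F)^h$.

Expand $u\in[0,1)^2$ in base $M$ as
$$u=\sum_{i\geq1}M^{-i}(\kappa l_i+r_i),\qquad l_i\in\{0,\dots,m-1\}^2,\quad r_i\in\{0,\dots,\kappa-1\}^2.$$
By subadditivity we may fix $r_1,\dots,r_h$ and keep weight at least $\frac12\epsilon^2N_0^h$, where $N_0=\#F_0$.

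Suppose that two of the remaining elements, with frequencies $u,u'$, are not linked. Then $\chi_F(v)=0$ for $v=M^{i-1}(u-u')$ and some $1\leq i\leq h$. Since $r_i=r_i'$, we have
$$v\equiv\frac{l_i-l_i'}{m}+\frac{\theta}{M}\pmod{\bz^2},$$
where $\theta\in(-1,1)^2$ is the difference of the fractional parts of $M^iu$ and $M^iu'$. So the factor of $\chi_F$ coming from the cube does not vanish at $v$, and $\chi_{F_0}(v)=0$. The choice of $\kappa$ gives $\theta=0$. Thus
\begin{equation}\label{equnlinked}
u,u'\mbox{ have the same digits after the $i$-th, and }\chi_{F_0}\left(\tfrac{l_i-l_i'}{m}\right)=0.
\end{equation}
In particular, elements whose digits differ after the $h$-th are linked. So we may fix those digits too, and keep weight at least $\frac14\epsilon^2N_0^h$.

Partition the remaining set by $l_h$, then by $l_{h-1}$, and so on. This gives a tree of depth $h$ whose leaves have weight at most $1$. Call two children of a node {\it orthogonal} if their digits $l,l'$ satisfy $\chi_{F_0}((l-l')/m)=0$. By \eqref{equnlinked}, if two children are not orthogonal, then every element of one is linked to every element of the other.

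Put $\eta=1/(2N_0m^2)$ and $\beta=(N_0-\frac12)/(N_0-1)$, so $1<\beta\leq N_0$. Call a child {\it heavy} if it has at least $\eta$ times the weight of its parent. We select a subtree, starting at the root. If a selected node has two heavy children that are not orthogonal, select both. Otherwise it has at most $N_0-1$ heavy children, by Lemma \ref{lemtile}(ii). The weights of the other children add up to at most $1/(2N_0)$ times its weight. So some child has at least $\beta/N_0$ times its weight, and we select that child.

If a path to a selected leaf branches $b$ times, then $1\geq\frac14\epsilon^2\beta^h\eta^b$. Hence $b\geq\delta h$ for large $h$, with $\delta=\log\beta/(2\log(1/\eta))$. There are thus at least $2^{\delta h}$ selected leaves. Take one element from each. These elements are pairwise linked, and their frequencies differ by elements of $U_h$.
\end{proof}

\section{Affine systems associated to polynomials}

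We now attach a pair $(R,B)$ to each polynomial $P\in\bz[X_1,\dots,X_\nu]$ of degree at most $q$, where $\nu$ and $q$ are as in Theorem \ref{thknown}(iii). Let $\|P\|$ be $1$ plus the sum of the absolute values of the coefficients.

\begin{definition}\label{defconst}
The following constants are chosen in order. None of them depends on $P$.
\begin{enumerate}
\item Choose $K\geq\nu$ with $\delta K\geq8\nu\log_2M$, and put $s=1+2K+2K\binom{\nu+q-1}{\nu}$. Let $\Delta$ be a positive common multiple of the Vandermonde determinants of all $(\nu+1)$-element subsets of $\{1,\dots,2K\}$.
\item Choose $J>s$ so large that $W:=\nu J+2^{3s+6}Ks$ satisfies $4(W+1)\log_2M\leq\delta KJ$.
\item Let $t_0$ be given by Theorem \ref{thknown}(iv) for subarrays of size $2^{14}$. By Ramsey's theorem, choose $r_0$ such that every coloring of the edges of the complete graph on $r_0$ vertices with $2KJ$ colors has a monochromatic clique with $2t_0$ vertices.
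\item Let $z_0$ be the total number of zeros of $\chi_E$ and $\chi_{F_0}$ modulo $\bz^2$. Choose $\ell$, and put $n=J\ell$ and $h=Kn$, so that $h\geq h_0$ and
\begin{equation}\label{eqconst}
2^{\delta h}>\left(r_0^4z_0M^{2\ell}\right)^{W+1}.
\end{equation}
This is possible because $M^{2\ell(W+1)}\leq2^{\delta h/2}$.
\item Let $Q\geq M^{n+1}$ be a power of $M$ which exceeds ten times the norm of every point of $(E+F_0)^{(n)}$.
\end{enumerate}
One more parameter, $\Omega$, is a power of $M$. It will depend on $\|P\|$.
\end{definition}

\begin{definition}\label{defforms}
Consider $\bq^D$ with the coordinates
$$u,\qquad y_i,\ y_i',\qquad x_i(f)\quad(\deg f\leq q),\qquad x_i'(f)\quad(\deg f<q),$$
where $1\leq i\leq2K$ and $f$ runs over the monomials in $X_1,\dots,X_\nu$. Extend $x_i(f)$ and $x_i'(f)$ linearly to polynomials $f$. Let $A$ be the expansive integer matrix which acts by
\begin{gather*}
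u\mapsto Q\Omega u,\qquad y_i\mapsto Qy_i,\qquad y_i'\mapsto(Q/M)y_i',\\
x_i(f)\mapsto Qx_i(f),\qquad x_i'(f)\mapsto Q\left(x_i'(f)+x_i(f)\right).
\end{gather*}

For $1\leq j\leq2K$ put $L_j=jX_1+j^2X_2+\dots+j^\nu X_\nu$. For $k\geq0$ define the linear forms
$$g_{j,0,k}=x_j(1)-\Omega^{-k}u,\qquad g_{j,1,k}=y_j-M^ky_j'.$$
Let $g_{j,2,k},\dots,g_{j,s,k}$ be the following forms, listed in an order independent of $k$:
\begin{equation}\label{eqforms}
x_i(P),\qquad x_i'(f)+x_i\left((L_j-k)f\right),\qquad(1\leq i\leq2K,\ \deg f<q).
\end{equation}
Finally, for $0\leq a<J$ put $c_a=M^{a\ell}$ and
$$\phi_{j,a,k}=\sum_{r=0}^sc_a^r\,g_{j,r,k}.$$
The form $\phi_{j,a,0}$ has integer coefficients, and
\begin{equation}\label{eqshift}
\phi_{j,a,0}\circ A^{-k}=Q^{-k}\phi_{j,a,k}.
\end{equation}
A triple $(j,a,k)$ with $k\geq1$ is called a {\it site}, of {\it type} $(j,a)$ and {\it level} $k$.
\end{definition}

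\begin{definition}\label{defsystem}
Let $d_0=2D$. We regard $\br^{d_0}$ as $(\br^2)^D$, so that all the coordinates and forms above now take values in $\br^2$. For an integer form $\phi$ and $b\in\bz^2$, let $\phi\otimes b\in\bz^{d_0}$ be defined by $(\phi\otimes b)\cdot t=b\cdot\phi(t)$.

Put $E_j=E$ for $j\leq K$ and $E_j=F_0$ for $j>K$. Write $Q\Omega=M^p$. The {\it system of $P$} is given by $R^T=A\otimes I_2$ and
$$B=\Big\{u\otimes b+\sum_{j,a}\phi_{j,a,0}\otimes\varepsilon_{j,a}\ :\ b\in(E+M^hF)^{(p)},\ \varepsilon_{j,a}\in E_j^{(\ell)}\Big\}.$$
\end{definition}

\begin{theorem}\label{threduction}
There is a constant $\Omega_0$, independent of $P$, such that for $\Omega>\Omega_0\|P\|$ the system of $P$ has the following properties.
\begin{enumerate}
\item[(i)] If $P$ has a zero in $\bz^\nu$, then $\mu_B$ is spectral.
\item[(ii)] If $\mu_B$ is spectral, then $P$ has a zero in $\Delta^{-1}\bz^\nu$.
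\end{enumerate}
\end{theorem}

The two parts are proved in sections 4 and 5. They imply the main theorem.

\begin{proof}[Proof of Theorem \ref{thmain}]
Given $P$, form the polynomials $P(r+\Delta X)$ for $r\in\{0,\dots,\Delta-1\}^\nu$. Their systems, each taken with the least admissible $\Omega$, can be computed from $P$. By Theorem \ref{threduction}, $P$ has no integer zero if and only if all of these $\Delta^\nu$ measures are non-spectral. So an enumeration of the non-spectral systems would contradict Theorem \ref{thknown}(iii). For $d>d_0$, use $R\oplus2I$ and $B\times\{0\}$.
\end{proof}

Both parts of Theorem \ref{threduction} use the following description of $L^2(\mu_B)$.

\begin{lemma}\label{lemmodel}
Let $V$ have law $\rho_h$, and for each site let $\varepsilon_{j,a,k}$ be uniform on $E_j^{(\ell)}$, all these variables being independent. Let $\K$ be the $L^2$-space of the family $(\varepsilon_{j,a,k})$. There is a unitary from $L^2(\mu_B)$ onto $L^2(\rho_h)\otimes\K$ which sends $e_t$ to $e_{u(t)}\otimes\psi_t$, where
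\begin{equation}\label{eqpsi}
\psi_t=\prod_{j,a,k}\exp\left(2\pi i\,Q^{-k}\phi_{j,a,k}(t)\cdot\varepsilon_{j,a,k}\right).
\end{equation}
\end{lemma}

\begin{proof}
Finite expansions in base $M$ with digits in $F+E$ are unique. The $y_j$-component of an element of $B$ is $\sum_ac_a\varepsilon_{j,a}$, so it determines the $\varepsilon_{j,a}$. It follows that a uniform element of $B$ is obtained by choosing all its digits from $E$, $F$ and $F_0$ independently and uniformly.

Let $X=\sum R^{-k}b_k$ have law $\mu_B$. By \eqref{eqshift}, $e_t(X)=e_{u(t)}(V)\psi_t$, where
$$V=\sum_{i\geq1}M^{-i}(\alpha_i+M^h\beta_i)=\sum_{i=1}^hM^{h-i}\beta_i+\sum_{i\geq1}M^{-i}(\alpha_i+\beta_{i+h})$$
with independent uniform $\alpha_i\in E$ and $\beta_i\in F$. So $V$ has law $\rho_h$. Put
\begin{equation}\label{eqeps}
\varepsilon_{j,k}=\sum_ac_a\varepsilon_{j,a,k}\in E_j^{(n)}.
\end{equation}
The $y_j$-component of $X$ is $\sum_kQ^{-k}\varepsilon_{j,k}$. By the choice of $Q$ it determines all the $\varepsilon_{j,k}$. Thus $X$ determines all the $\varepsilon_{j,a,k}$, and then $V$. Hence $f\mapsto f(X)$ is the required unitary.
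\end{proof}

\section{Spectra associated to integer zeros}

An integer zero of $P$ singles out $K$ of the variables \eqref{eqeps}. Together they complete $\rho_h$ to a dilate of $\rho_0$. The remaining variables can be arranged in towers of Hadamard triples.

We use one elementary fact repeatedly. Let $(f_\alpha)$ and $(g_\beta)$ be orthonormal bases for the $L^2$-spaces of two probability spaces, and let $U_\alpha$ be functions of modulus one on the second space. Then
\begin{equation}\label{eqtwist}
(f_\alpha\otimes U_\alpha g_\beta)_{\alpha,\beta}\mbox{ is an orthonormal basis for the product.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{threduction}(i)]
Let $z\in\bz^\nu$ and $P(z)=0$. Choose an integer $k_0$ such that $k_j:=k_0+L_j(z)\geq1$ for all $j$. Define $\xi\in\bq^D$ by
\begin{gather*}
u=1,\qquad y_i=Q^{k_i}M^{(i-1)n},\qquad y_i'=0,\\
x_i(f)=\Omega^{-k_i}f(z),\qquad x_i'(f)=k_0\Omega^{-k_i}f(z).
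\end{gather*}
Then $g_{j,r,k_j}(\xi)=0$ for all $r\neq1$, and therefore
\begin{equation}\label{eqspecial}
Q^{-k_j}\phi_{j,a,k_j}(\xi)=c_aM^{(j-1)n}.
\end{equation}

Call the variables $\varepsilon_{j,k_j}$ with $j\leq K$ {\it special}, and put
$$V'=V+\sum_{j=1}^KM^{(j-1)n}\varepsilon_{j,k_j}.$$
The law of $V'$ is $\delta_{E^{(h)}}*\rho_h$, which is normalized Lebesgue measure on $M^hT$. By the essential disjointness in Definition \ref{defrho}, $V'$ determines $V$ and the special variables almost surely. Its law has a spectrum $\Gamma$, by Theorem \ref{thknown}(i). For $\gamma\in\Gamma$ consider the frequency $\xi\otimes\gamma\in(\br^2)^D$. By \eqref{eqpsi} and \eqref{eqspecial}, its exponential is $e_\gamma(V')$ times a function of modulus one of the non-special variables.

By \eqref{eqtwist}, it remains to find exponentials which depend only on the non-special variables and form an orthonormal basis for their $L^2$-space. We do this separately for each pair of indices $j,j+K$, where $j\leq K$, and then take products. We use frequencies whose only non-zero coordinates are $y_j$, $y_j'$ and $y_{j+K}$. The exponential of such a frequency is
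\begin{equation}\label{eqprivate}
\prod_{k\geq1}\exp\left(2\pi i\,Q^{-k}\left[(y_j-M^ky_j')\cdot\varepsilon_{j,k}+y_{j+K}\cdot\varepsilon_{j+K,k}\right]\right).
\end{equation}

Pair the non-special variables by setting
$$\zeta_i=\varepsilon_{j,i}+\varepsilon_{j+K,i}\quad(i<k_j),\qquad\zeta_i=\varepsilon_{j,i+1}+\varepsilon_{j+K,i}\quad(i\geq k_j).$$
Each $\zeta_i$ is uniform on $S=(E+F_0)^{(n)}$ and determines its two summands. The triple $(MI,E+F_0,\kappa\{0,\dots,m-1\}^2)$ is Hadamard. Its $n$-th iterate shows that $\delta_S$ has a spectrum $L\subset M^{-n}\bz^2$.

For $i<k_j$ choose an integer $a_i$ with $a_i(M^{k_j-i}-1)\equiv1\pmod{M^n}$. For $l\in L$ take
$$y_j'=a_i(Q/M)^il,\qquad y_j=M^{k_j}y_j',\qquad y_{j+K}=Q^il.$$
The coefficient of $\varepsilon_{j,k}$ in \eqref{eqprivate} is then $a_i(Q/M)^{i-k}(M^{k_j-k}-1)l$. It lies in $\bz^2$ for $k<i$, is congruent to $l$ for $k=i$, and vanishes for $k=k_j$. The coefficient of $\varepsilon_{j+K,k}$ is $Q^{i-k}l$. So \eqref{eqprivate} equals $e_l(\zeta_i)$ times a function of modulus one of $\zeta_{i+1},\zeta_{i+2},\dots$.

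For the remaining $\zeta_i$, note that $(QI,S,QL)$ is a Hadamard triple and that $\mu_{QI,S}$ is supported in $(-\frac12,\frac12)^2$. The exponentials with integer frequencies are therefore total in $L^2(\mu_{QI,S})$, so its Fourier transform does not vanish on a whole coset of $\bz^2$. Theorem \ref{thknown}(i) gives a spectrum $\Gamma'\subset\bz^2$. For $\gamma\in\Gamma'$ take
$$y_j=Q^{k_j}\gamma,\qquad y_j'=0,\qquad y_{j+K}=Q^{k_j-1}\gamma.$$
Then \eqref{eqprivate} equals $e_\gamma(\sum_{i\geq k_j}Q^{k_j-1-i}\zeta_i)$. This sum has law $\mu_{QI,S}$ and determines its digits. So these exponentials form an orthonormal basis for the functions of $(\zeta_i)_{i\geq k_j}$. Now apply \eqref{eqtwist} for $i=k_j-1,\dots,1$ in turn.
\end{proof}

\section{Zeros associated to spectra}

For the converse we can assume nothing about the form of the spectrum. Proposition \ref{prclique} gives many frequencies whose vectors $\psi_\lambda$ are pairwise orthogonal, and each orthogonality is a congruence at some site. We will show that a single difference of frequencies satisfies few of these congruences unless $P$ has a zero. We will also show that many differences cannot all use different sites.

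\begin{definition}\label{defpi}
Let $\cZ\subset\br^2$ be the union of the zero sets of $\chi_{E^{(\ell)}}$ and $\chi_{F_0^{(\ell)}}$. It is symmetric, disjoint from $\bz^2$, and consists of at most $z_0M^{2\ell}$ cosets of $\bz^2$. So the group generated by $\cZ\cup\bz^2\cup U_h$ is finitely generated. Fix a $\bq$-linear map $\pi:\br^2\to\bq$ which takes integer values on this group and does not vanish on the finite set $U_h$. Put $H=\max_{U_h}|\pi|$. We apply $\pi$ to $(\br^2)^D$ coordinate by coordinate. Then
\begin{equation}\label{eqpi}
Q^{-k}\phi_{j,a,k}(t)\in\cZ\cup\bz^2\quad\Longrightarrow\quad\phi_{j,a,k}(\pi t)\in\bz.
\end{equation}
Call $\xi\in\bq^D$ {\it admissible} if $u(\xi)$ is an integer with $1\leq|u(\xi)|\leq H$.
\end{definition}

Below, $C$ denotes constants that depend on neither $P$ nor $\Omega$, and $\Omega_0$ is chosen large in terms of them. We start with three lemmas.

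\begin{lemma}\label{lemgap}
Let $C\geq2$, $\Omega>C^9$ and $b\geq1$. For $i\in I$ let
$$G_i=\sum_{k\in S_i}\gamma_{ik}\Omega^{-k},\qquad\gamma_{ik}\in\bz,$$
where the $S_i$ are non-empty sets of at most four positive integers, with pairwise disjoint convex hulls. For $I'\subset I$ let $\sigma(I')$ be the diameter of $\bigcup_{i\in I'}S_i$. Assume that:
\begin{enumerate}
\item[(a)] no non-empty sum of consecutive terms of any $G_i$ is zero;
\item[(b)] every $b$-element subset of $I$ has a non-empty subset $I'$ for which there are non-zero integers $d_i$ with
$$\sum_{i\in I'}d_iG_i\in\bz,\qquad\sum_{i\in I'}\sum_{k\in S_i}|d_i\gamma_{ik}|\leq C^{\sigma(I')+1}.$$
\end{enumerate}
Then $\#I<2^{b+1}$.
\end{lemma}

\begin{proof}
Suppose not, and start with $2^{b+1}$ of the sets $S_i$. Perform the following step $b+1$ times. Let $[\alpha,\beta]$ be the convex hull of the current sets. At most one of them has the midpoint in its convex hull, so half of them lie strictly on one side of the midpoint. Continue with this half, and {\it select} the set that contains the endpoint on the other side. Call the selected set {\it upper} or {\it lower} according as this endpoint is $\beta$ or $\alpha$.

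Discard the first selected lower set, or any selected set if none is lower. Apply (b) to the other $b$ selected sets, and write $\sigma=\sigma(I')$. List $0$ and the elements of $\bigcup_{i\in I'}S_i$ in increasing order. Call a gap from $k$ to $k+g$ in this list {\it wide} if $g\geq\sigma/8$, so that $\sigma+1\leq9g$. The sum of the terms of $\sum d_iG_i$ with exponents above such a gap lies in $\Omega^{-k}\bz$. Its absolute value is at most $C^{9g}\Omega^{-k-g}<\Omega^{-k}$. So {\it the terms above a wide gap add up to zero}.

If $I'=\{i\}$, then a gap inside $S_i$ is wide, or else $\sigma=0$ and the gap starting at $0$ is wide. This contradicts (a).

Otherwise let $S_i$ be the first selected set with $i\in I'$. It contains an endpoint of its interval $[\alpha,\beta]$, and the other sets indexed by $I'$ lie in the opposite half. The distance from that endpoint to these sets is at least $(\beta-\alpha)/2\geq\sigma/2$. It is made up of at most four gaps, so one of them is wide.

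If $S_i$ is upper, the terms above this gap are consecutive terms of $d_iG_i$, contrary to (a). If $S_i$ is lower, then the discarded lower set was selected earlier, from an interval $[\alpha',\beta']$. All our exponents lie in the upper half of that interval, so they exceed $(\beta'-\alpha')/2\geq\sigma$. Thus the gap starting at $0$ is also wide. The terms between the two wide gaps add up to zero, and they are consecutive terms of $d_iG_i$. This again contradicts (a).
\end{proof}

Put $v(k)=(1,k,M^k)$. The vector $v(k+1)$ is obtained from $v(k)$ by a fixed invertible linear map. So linear relations among such vectors do not change when all the levels are translated by the same amount.

\begin{lemma}\label{lemfew}
Suppose that $P$ has no zero in $\Delta^{-1}\bz^\nu$ and that $\xi$ is admissible. Then $\phi_{j,a,k}(\xi)\in\bz$ for at most $W$ sites.
\end{lemma}

\begin{proof}
In this proof all coordinates and forms are evaluated at $\xi$.

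First fix $j$. There are $\alpha_0,\dots,\alpha_s\in\bq^3$, independent of $a$ and $k$, such that
$$\phi_{j,a,k}=\sum_{r=0}^sc_a^r\,v(k)\cdot\alpha_r-u\Omega^{-k}.$$
Suppose that $\phi_{j,a_i,k_i}\in\bz$ for $i\in I$, with distinct levels $k_i$, and put $G_i=u\Omega^{-k_i}$. Among any $3s+4$ of the vectors $(c_{a_i}^rv(k_i))_{0\leq r\leq s}\in\bz^{3s+3}$ there is a minimal dependent family, indexed by some $I'$. Translate its levels so that the smallest is $0$. Cramer's rule then gives a relation with non-zero integer coefficients $|d_i|\leq C^{\sigma(I')+1}$, and this relation implies $\sum d_iG_i\in\bz$. By Lemma \ref{lemgap}, fewer than $2^{3s+5}$ levels occur for each $j$.

Call $(j,k)$ {\it full} if $\phi_{j,a,k}\in\bz$ for more than $s$ values of $a$. The pairs that are not full account for at most $2K\cdot2^{3s+5}s$ sites. It remains to show that at most $\nu$ pairs are full.

Let $\Delta_1$ be a positive common multiple of the Vandermonde determinants of any $s+1$ of the $c_a$. If $(j,k)$ is full, then
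\begin{equation}\label{eqfull}
g_{j,r,k}\in\Delta_1^{-1}\bz,\qquad(0\leq r\leq s).
\end{equation}
If $(j,k)$ and $(j,k')$ are both full, then $\Delta_1u(\Omega^{-k}-\Omega^{-k'})\in\bz$. For $\Omega>\Delta_1H$ this forces $k=k'$.

Suppose that $(j,k_j)$ is full for $\nu+1$ distinct indices $j$. The Vandermonde system $k_j=w+L_j(z)$ has a solution $(w,z)\in\Delta^{-1}\bz^{\nu+1}$. Let $k=k_i$ be the largest of these levels, and write $x=x_i$ and $x'=x_i'$. By \eqref{eqforms} and \eqref{eqfull}, for each monomial $f$ of degree less than $q$ and each of our indices $j$,
$$\left(x'(f)-wx(f)\right)+\sum_{r=1}^\nu j^r\,x\left((X_r-z_r)f\right)\in\Delta_1^{-1}\bz.$$
Solving this system, we get $x((\Delta X_r-\Delta z_r)f)\in\Delta_1^{-1}\bz$ for every $r$.

The polynomial $\Delta^qP$ is an integer polynomial in $\Delta X_1,\dots,\Delta X_\nu$. So $N:=\Delta^qP(z)$ is an integer, and $\Delta^qP-N$ is an integer combination of the polynomials $(\Delta X_r-\Delta z_r)f$. Since also $x(P)\in\Delta_1^{-1}\bz$, it follows that $Nx(1)\in\Delta_1^{-1}\bz$. Now \eqref{eqfull} for $g_{i,0,k}$ gives
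$$\Delta_1Nu\,\Omega^{-k}\in\bz.$$
But $|z|\leq Ck$, so $|\Delta_1Nu|\leq C\|P\|k^q<\Omega^k$. Hence $N=0$, and $z$ is a zero of $P$ in $\Delta^{-1}\bz^\nu$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lemarray}
Fix a type, and write $\phi_k$ for its form at level $k$. There do not exist $\xi_i,\eta_j\in\bq^D$ and pairwise distinct levels $k_{ij}$, $1\leq i,j\leq t_0$, such that every $\xi_i-\eta_j$ is admissible and $\phi_{k_{ij}}(\xi_i-\eta_j)\in\bz$.
\end{lemma}

\begin{proof}
Suppose they exist. By Theorem \ref{thknown}(iv), after exchanging the two families if necessary, we can keep $2^{14}$ indices $i$ and four indices $j$ so that the sets $S_i=\{k_{ij}\}_j$ have disjoint convex hulls. There is a linear map $\alpha:\bq^D\to\bq^3$ with
$$\phi_k(\xi)=v(k)\cdot\alpha(\xi)-u(\xi)\Omega^{-k}.$$
Let $c_{ij}$ be the signed $3\times3$ minors of the four vectors $v(k_{ij}-\min S_i)$, so that $\sum_jc_{ij}v(k_{ij})=0$. Then
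\begin{equation}\label{eqG}
G_i:=\sum_jc_{ij}\,u(\xi_i-\eta_j)\,\Omega^{-k_{ij}}\equiv-\sum_jc_{ij}\,v(k_{ij})\cdot\alpha(\eta_j)\pmod\bz.
\end{equation}
We verify the hypotheses of Lemma \ref{lemgap} with $b=13$. This will be a contradiction.

Among any $13$ of the vectors $(c_{ij}v(k_{ij}))_j\in\bz^{12}$ there is a minimal dependent family, indexed by some $I'$. After translating its levels so that the smallest is $0$, all entries are bounded by $C^{\sigma(I')+1}$. Cramer's rule and \eqref{eqG} give (b).

For (a) we use the Hermite--Genocchi formula for divided differences:
$$|\det(v(k_1),v(k_2),v(k_3))|=(\log M)^2\prod_{r<r'}|k_r-k_{r'}|\int M^{\theta_1k_1+\theta_2k_2+\theta_3k_3}\,d\theta_1\,d\theta_2,$$
where the integral is over $\theta_r\geq0$, $\theta_1+\theta_2+\theta_3=1$. In particular, every $c_{ij}$ is non-zero. Let $k_{ij}$ and $k_{ij'}=k_{ij}+g$ be consecutive elements of $S_i$. Up to sign, the minor $c_{ij'}$ is obtained from $c_{ij}$ by lowering one node by $g$. This decreases the integral, and multiplies each of two differences by at most $1+g$. So $|c_{ij'}|\leq4^g|c_{ij}|$. If $\Omega>8H$, each term of $G_i$ is therefore less than half the preceding one in absolute value, and (a) follows.
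\end{proof}

\begin{proof}[Proof of Theorem \ref{threduction}(ii)]
Suppose that $\Lambda$ is a spectrum for $\mu_B$ and that $P$ has no zero in $\Delta^{-1}\bz^\nu$. By Lemma \ref{lemmodel} and Proposition \ref{prclique}, there is a finite set $Y\subset\Lambda$ with $\#Y\geq2^{\delta h}$ such that, for distinct $\lambda,\lambda'\in Y$, the vector $\pi(\lambda-\lambda')$ is admissible and $\psi_\lambda\perp\psi_{\lambda'}$.

Define the {\it value} of $\lambda$ at the site $(j,a,k)$ to be $Q^{-k}\phi_{j,a,k}(\lambda)$ modulo $\bz^2$. By \eqref{eqpsi},
$$\ip{\psi_\lambda}{\psi_{\lambda'}}=\prod_{j,a,k}\chi_{E_j^{(\ell)}}\left(Q^{-k}\phi_{j,a,k}(\lambda-\lambda')\right).$$
The factors tend to $1$ geometrically in $k$, so the product vanishes only if a factor does. For each pair of distinct elements of $Y$ we can thus fix a site at which their values differ by an element of $\cZ$. We call it the {\it witness} of the pair.

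Put $\Theta=r_0^4z_0M^{2\ell}$. We shrink $Y$ as follows. Whenever some unmarked site has the same value on at least $\#Y/\Theta$ elements of the current set $Y$, keep only these elements and mark the site. Suppose that this could be done $W+1$ times. By \eqref{eqconst}, two distinct elements $\lambda,\lambda'$ would remain. They have equal values at $W+1$ sites. By \eqref{eqpi}, the vector $\pi(\lambda-\lambda')$ would then contradict Lemma \ref{lemfew}.

So the process stops. In the final set $Y$, each unmarked site takes each value on fewer than $\#Y/\Theta$ elements. In particular $\#Y>\Theta$. The witness of a pair in $Y$ is never a marked site, because $\cZ\cap\bz^2=\emptyset$.

Choose $\lambda_1,\dots,\lambda_{r_0}$ independently and uniformly from $Y$. Two given choices coincide with probability less than $r_0^{-4}$. Next consider two different pairs of indices, and take an index which belongs to the second pair but not to the first. Condition on all the other choices. If the first pair consists of distinct points, this fixes its witness. For the second pair to have the same witness, the last point must take one of at most $z_0M^{2\ell}$ values at that site. This also has probability less than $r_0^{-4}$. There are fewer than $r_0^4$ events of the two kinds. So we can choose distinct $\lambda_1,\dots,\lambda_{r_0}$ whose pairs all have different witnesses.

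Color each pair by the type of its witness. By the choice of $r_0$, there are $2t_0$ points all of whose pairs have the same type. The levels of their witnesses are then pairwise distinct. Split these points into two halves and apply $\pi$. By \eqref{eqpi} we obtain a configuration which Lemma \ref{lemarray} excludes. This contradiction completes the proof.
\end{proof}

\end{document}
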